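# The p-harmonic boundary, proper proximality and group laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a countable group whose first reduced $\ell^p$-cohomology is non-zero for some $1<p<\infty$. We prove that $\Gamma$ is properly proximal, answering a question of Osin, Toyosawa and Yang. We also prove that, modulo a finite normal subgroup, $\Gamma$ is mixed-identity-free and C\*-simple. In particular, every countable group that satisfies a law has vanishing first $\ell^2$-Betti number. One step of the proof establishes the degree-one case of Gromov's conjecture on the $\ell^p$-cohomology of amenable groups.

## 1. Introduction

Throughout, $\Gamma$ is a countable group, $1<p<\infty$, and $R_gf(x)=f(xg)$.

Puls [P] studied the reduced cohomology $\bar H^1(\Gamma,\ell^p\Gamma)$ through the values at infinity of bounded functions of finite $p$-energy. He showed that, for an infinite finitely generated group, it is non-zero exactly when the $p$-harmonic boundary has more than one point. We also work with such functions, and obtain dynamical and algebraic information about $\Gamma$.

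An infinite group $\Gamma$ is *properly proximal* [BIP] if there is no left-invariant state on
$$\mathbb S(\Gamma)=\{\varphi\in\ell^\infty\Gamma: R_t\varphi-\varphi\in c_0\Gamma\text{ for all }t\in\Gamma\}.$$
A group $G$ is *mixed-identity-free* if for every non-trivial $w\in G*\langle x\rangle$ there is $g\in G$ with $w(g)\ne e$. It is *C\*-simple* if its reduced C\*-algebra is simple. A *law* always means a non-trivial law.

**Theorem A.** *Suppose that $\bar H^1(\Gamma,\ell^p\Gamma)\neq0$ for some $1<p<\infty$. Then $\Gamma$ has a largest finite normal subgroup $K$, and:*

1. *$\Gamma$ is properly proximal;*
2. *$\Gamma/K$ is mixed-identity-free;*
3. *$\Gamma/K$ is C\*-simple.*

**Corollary B.** *If $\Gamma$ satisfies a law, then $\bar H^1(\Gamma,\ell^p\Gamma)=0$ for all $1<p<\infty$, and $\beta_1^{(2)}(\Gamma)=0$. The same holds if $\Gamma$ has an infinite normal subgroup that satisfies a law or is amenable.*

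### Previous results and what is new

**Proper proximality.** Boutonnet, Ioana and Peterson [BIP] proved proper proximality for groups with a proper cocycle into a non-amenable unitary representation. Ding [D] proved it for exact groups with $\beta_1^{(2)}>0$. Osin, Toyosawa and Yang [OTY, Theorem 1.6] proved it for finitely generated groups with $\beta_1^{(2)}>0$. They asked whether non-vanishing of the first reduced $\ell^p$-cohomology suffices [OTY, Section 5]. Part (1) answers this for every $p$ and every countable group.

**Laws.** Feldkamp and Kionke [FK] proved that $\beta_1^{(2)}$ vanishes for free Burnside groups of large prime exponent. Donoso-Echenique and Silva [DS] proved cost one, and hence vanishing of $\beta_1^{(2)}$, for free Burnside groups of odd exponent at least $665$. They also treated the quotients $H/H^n$ of non-elementary torsion-free hyperbolic groups, for large odd $n$.

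Corollary B gives vanishing for every law. It covers all groups of bounded exponent, including all Tarski monsters of prime exponent. It does not decide whether such groups have cost one.

The hypothesis cannot be replaced by "$\Gamma$ has no non-abelian free subgroup", since there are torsion groups with $\beta_1^{(2)}>0$ [LO]. These examples also show that part (2) does not follow from its analogue for acylindrically hyperbolic groups [HO].

**Amenable groups.** As observed in [OTY], part (1) strengthens the degree-one case of Gromov's conjecture [Gr2] that amenable groups have no reduced $\ell^p$-cohomology. That case was known for $p=2$ [CG] and for $p\le2$ [Go1]. For all $p$ it was known for special classes, including groups with controlled Følner sequences [T] and Liouville groups [Go1]. We prove it in general as Corollary 3.2.

**C\*-simplicity.** For $p=2$, part (3) follows from [BKKO] and [CG]. We obtain it for every $p$.

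### Method

Section 3 shows that a bounded function of finite energy has a single value at infinity along a sufficiently large amenable group. Section 4 uses boundary values to extend a cocycle to points at infinity. Section 5 shows that a random path sees different boundary values in its two directions, and that this prevents a word in a long random walk from closing up. Section 6 compares boundary values along conjugate amenable subgroups.

## 2. Preliminaries

For $f:\Gamma\to\mathbb R$ put $b_f(g)=R_gf-f$, and let
$$D_p(\Gamma)=\{f: b_f(g)\in\ell^p\Gamma\text{ for all }g\in\Gamma\}.$$
This space is invariant under left translations. For $f\in D_p(\Gamma)$ and $b=b_f$ we have
$$b(gh)=b(g)+R_gb(h),\qquad \lim_{x\to\infty}\big(f(xg)-f(x)\big)=0. \tag{2.1}$$
In particular, $g\mapsto\|b(g)\|_p$ is subadditive and symmetric.

Every cocycle $b:\Gamma\to\ell^p\Gamma$ equals $b_f$ for $f(x)=b(x)(e)$. Call $f\in D_p(\Gamma)$ *trivial* if, for every finite $Q\subset\Gamma$,
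$$\inf_{u\in\ell^p\Gamma}\ \sum_{g\in Q}\|b_{f-u}(g)\|_p^p=0. \tag{2.2}$$
By definition, $\bar H^1(\Gamma,\ell^p\Gamma)=0$ means that every $f\in D_p(\Gamma)$ is trivial.

The following lemma is standard; compare [Go1].

**Lemma 2.1.** *Let $f\in D_p(\Gamma)$.*

*(i) If $f-c\in c_0\Gamma$ for some constant $c$, then $f$ is trivial.*

*(ii) If $f$ is non-trivial, then $\sup_g\|b_f(g)\|_r=\infty$ for every $r\in[p,\infty)$.*

*(iii) If $f$ is non-trivial, then so is some bounded element of $D_p(\Gamma)$.*

*Proof.* Let $f_M=\max(-M,\min(f,M))$. Both $|b_{f_M}(g)|$ and $|b_{f-f_M}(g)|$ are bounded pointwise by $|b_f(g)|$. By dominated convergence, $\|b_{f_M}(g)\|_p\to0$ as $M\to0$, and $\|b_{f-f_M}(g)\|_p\to0$ as $M\to\infty$.

The second limit gives (iii). The first gives (i), since we may assume $c=0$, and then $f-f_M$ has finite support.

If the supremum in (ii) is finite, the affine isometric action $u\mapsto R_gu+b_f(g)$ on the uniformly convex space $\ell^r\Gamma$ has a bounded orbit. It therefore has a fixed point $u$. Then $f+u$ is constant, so $f$ is trivial by (i). ∎

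We use the following published results.

* **(F1)** Let $H$ be finitely generated. If $H$ is virtually nilpotent, then $\bar H^1(H,\ell^pH)=0$ ([HS]; see [P, Section 7]). Otherwise, for every Cayley graph of $H$ and every $d>1$, there is $\kappa>0$ such that each finite set $A$ has at least $\kappa|A|^{1-1/d}$ boundary edges [Gr1, CS].
* **(F2)** Let $\Gamma$ be infinite and let $Z=\beta\Gamma\setminus\Gamma$ be its Stone–Čech boundary. Then $\Gamma$ is properly proximal if and only if the right-invariant part of $C(Z)^{**}$ has no left-invariant state [BIP, Theorem 4.3].
* **(F3)** A group $G$ fails to be C\*-simple if and only if there are an amenable subgroup $H$ and a finite subset of $G\setminus\{e\}$ that meets every conjugate of $H$ [K, Theorem 1.1].
* **(F4)** If $\bar H^1(\Gamma,\ell^2\Gamma)=0$, then $\beta_1^{(2)}(\Gamma)=0$ ([CG]; [PT, Section 2]).

## 3. A single boundary value along amenable groups

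Let $H$ be a countably infinite group. Let $\mu$ be a symmetric probability measure whose support generates $H$. The support may be infinite. Put
$$\langle A,B\rangle=\sum_{x\in A,\,y\in B}\mu(x^{-1}y),\qquad \partial A=\langle A,H\setminus A\rangle,$$
$$\mathcal E(f)=\sum_{x,y\in H}\mu(x^{-1}y)|f(x)-f(y)|^p.$$

**Proposition 3.1.** *Suppose that $H$ is amenable, and that for some $d>p$ and $\kappa>0$,*
$$\partial A\ge\kappa|A|^{1-1/d}\quad\text{for all finite }A\subset H.$$
*Let $r=dp/(d-p)$. For every bounded $f:H\to\mathbb R$ with $\mathcal E(f)<\infty$, there is a constant $c$ such that*
$$\|f-c\|_r\le C\,\mathcal E(f)^{1/p},$$
*where $C$ depends only on $d,p,\kappa$. In particular, $f(h)\to c$ as $h\to\infty$.*

The idea that isoperimetrically optimal sets are well connected appears in [LG] and [Go2]. We optimize a penalized ratio, which yields Følner sets satisfying a uniform Sobolev inequality.

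*Proof.* **Step 1: choice of Følner sets.** Put $\theta=1-1/d$. For finite non-empty $A$ define
$$\Phi(A)=\frac{\partial A-\frac\kappa2|A|^\theta}{|A|}.$$
By hypothesis,
$$\frac{\partial A}{2|A|}\le\Phi(A)\le\frac{\partial A}{|A|}.$$
Since $\partial A=\sum_s\mu(s)|As\setminus A|$, amenability and dominated convergence give finite sets $F_n'$ with $\partial F_n'/|F_n'|\to0$. Let $F_n$ minimize $\Phi$ among the non-empty subsets of $F_n'$. Then
$$\partial F_n/|F_n|\le 2\Phi(F_n')\to0. \tag{3.1}$$

Fix $F=F_n$. Every $A\subset F$ satisfies
$$\partial A\ge\Phi(F)|A|+\tfrac\kappa2|A|^\theta,$$
with equality for $A=F$. The terms involving $\Phi(F)$ therefore cancel in the following estimate:
$$2\langle A,F\setminus A\rangle=\partial A+\partial(F\setminus A)-\partial F\ge\tfrac\kappa2\big(|A|^\theta+|F\setminus A|^\theta-|F|^\theta\big).$$
For $0<s\le t$, concavity gives $(s+t)^\theta-t^\theta\le\theta st^{\theta-1}\le\theta s^\theta$. Hence
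$$\langle A,F\setminus A\rangle\ge\frac{\kappa}{4d}|A|^\theta\qquad(A\subset F,\ |A|\le|F|/2). \tag{3.2}$$

**Step 2: a Sobolev inequality on $F$.** This is the classical Federer–Fleming–Maz'ya argument. Let $v\ge0$ be a function on $F$ whose support has at most $|F|/2$ points. Put $\alpha=r\theta>1$, so that $(\alpha-1)p/(p-1)=r$. Minkowski's inequality, (3.2) and Hölder's inequality give
$$\begin{aligned}
\|v\|_r^\alpha=\|v^\alpha\|_{1/\theta}
&\le\int_0^\infty|\{v^\alpha>t\}|^\theta\,dt\\
&\le\frac{2d}\kappa\sum_{x,y\in F}\mu(x^{-1}y)\,|v(x)^\alpha-v(y)^\alpha|\\
&\le\frac{4d\alpha}\kappa\sum_{x,y\in F}\mu(x^{-1}y)\,v(x)^{\alpha-1}|v(x)-v(y)|\\
&\le\frac{4d\alpha}\kappa\,\|v\|_r^{\alpha-1}\Big(\sum_{x,y\in F}\mu(x^{-1}y)|v(x)-v(y)|^p\Big)^{1/p}.
\end{aligned}$$
Apply this to the positive and negative parts of $f-c_F$, where $c_F$ is a median of $f$ on $F$. With $C=8d\alpha/\kappa$ we get
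$$\|f-c_F\|_{\ell^r(F)}\le C\,\mathcal E(f)^{1/p},\qquad |c_F|\le\|f\|_\infty. \tag{3.3}$$
The weights are left-invariant, so (3.2) and (3.3) also hold for every left translate of $F$.

**Step 3: exhaustion.** By (3.1), $|F_ns\setminus F_n|=o(|F_n|)$ for every $s$ in the support of $\mu$. By subadditivity this holds for every $s\in H$. Thus, given a finite $Q\subset H$, there are $n$ and $x\in F_n$ with $xQ\subset F_n$. Applying (3.3) to $x^{-1}F_n$ gives a constant $c_Q$ with
$$\|f-c_Q\|_{\ell^r(Q)}\le C\,\mathcal E(f)^{1/p},\qquad |c_Q|\le\|f\|_\infty.$$
Let $Q$ increase to $H$ along a sequence for which $c_Q$ converges, and apply Fatou's lemma. ∎

**Corollary 3.2.** *If $\Gamma$ is amenable, then $\bar H^1(\Gamma,\ell^p\Gamma)=0$ for all $1<p<\infty$.*

*Proof.* For finitely generated groups, combine (F1), Lemma 2.1(i) and (iii), and Proposition 3.1 with $\mu$ uniform on a finite symmetric generating set.

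In general, let $f\in D_p(\Gamma)$, let $Q$ be finite, and put $H=\langle Q\rangle$. The finite sum $\sum_{g\in Q}\|b_f(g)\|_p^p$ splits into contributions from the cosets $xH$. Outside a suitable finite collection of cosets, the total contribution is arbitrarily small, and there we take $u=0$. On each of the finitely many remaining cosets, choose $u$ by applying the finitely generated case to $h\mapsto f(xh)$. This proves (2.2). ∎

**For the rest of the proof of Theorem A, assume that $\bar H^1(\Gamma,\ell^p\Gamma)\ne0$.** Then $\Gamma$ is non-amenable, and $D_p(\Gamma)$ contains a bounded non-trivial function.

## 4. Proper proximality

*Proof of Theorem A(1).* Fix a bounded non-trivial $f\in D_p(\Gamma)$ and put $b=b_f$. Let $\mathcal B$ be the space of bounded right-invariant Borel functions on $Z=\beta\Gamma\setminus\Gamma$.

Integration against Radon measures maps $\mathcal B$ into the right-invariant part of $C(Z)^{**}$. This map is unital, positive and left-equivariant. If $\Gamma$ is not properly proximal, (F2) therefore gives a left-invariant mean $\tau$ on $\mathcal B$. We use $\tau$ to construct an invariant mean on $\Gamma$.

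**Boundary values of the cocycle.** The set
$$Z_\infty=\{z\in Z:\lim_{g\to z}\|b(g)\|_p=\infty\}$$
is closed and invariant under both left and right translations. For $z\notin Z_\infty$ define
$$b_z(x)=\lim_{g\to z}f(xg)-f(x).$$
In the language of [P], this is $\hat f(x\xi)-f(x)$, where $\xi$ is the image of $z$ in the $p$-Royden boundary. Each coordinate $b_z(x)$ is continuous in $z$. Bounding finite partial sums shows that $b_z\in\ell^p\Gamma$. By (2.1),
$$b_{zt}=b_z,\qquad b_{hz}=R_hb_z+b(h)\qquad(h,t\in\Gamma). \tag{4.1}$$

For $M>0$, the set $Z_M=\{z\notin Z_\infty:\|b_z\|_p\le M\}$ is Borel and right-invariant. Every $z\in hZ_M$ satisfies $\|b_z-b(h)\|_p\le M$. By Lemma 2.1(ii), there are infinitely many $h$ for which the vectors $b(h)$ are pairwise more than $2M$ apart. The corresponding sets $hZ_M$ are disjoint, so
$$\tau(1_{Z_M})=0\quad\text{for every }M>0. \tag{4.2}$$

**Transfer to $\Gamma$.** For $\varphi\in\ell^\infty\Gamma$ and $u\in\ell^p\Gamma\setminus\{0\}$ put
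$$\varphi[u]=\|u\|_p^{-p}\sum_x\varphi(x)|u(x)|^p,$$
and put $\varphi[0]=\varphi(e)$. For unit vectors $u,u'$, Hölder's inequality gives $\||u|^p-|u'|^p\|_1\le2p\|u-u'\|_p$. Consequently, for $u\neq0$,
$$|\varphi[u+v]-\varphi[u]|\le4p\|\varphi\|_\infty\frac{\|v\|_p}{\|u\|_p},\qquad \varphi[R_hu]=(R_{h^{-1}}\varphi)[u]. \tag{4.3}$$
Define
$$T\varphi(z)=\begin{cases}\lim_{g\to z}\varphi[b(g)],&z\in Z_\infty,\\ \varphi[b_z],&z\notin Z_\infty.\end{cases}$$
The first line is the $\ell^p$ version of a construction in [BIP, Section 3].

The function $T\varphi$ is bounded and Borel. It is right-invariant off $Z_\infty$ by (4.1). It is right-invariant on $Z_\infty$ by (4.3), since $\|b(gt)-b(g)\|_p=\|b(t)\|_p$. Thus $T:\ell^\infty\Gamma\to\mathcal B$ is linear, positive and unital.

By (2.1), (4.1) and (4.3), every $z\in Z\setminus Z_M$ satisfies
$$|T\varphi(hz)-T(R_{h^{-1}}\varphi)(z)|\le4p\|\varphi\|_\infty\|b(h)\|_p/M.$$
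Apply $\tau$, use (4.2), and let $M\to\infty$. This shows that $\tau\circ T$ is a right-invariant mean on $\Gamma$, contradicting non-amenability. ∎

We next record a consequence for random walks. For a $\Gamma$-valued random variable $Y$, write
$$\operatorname{at}(Y)=\sup_g\mathbb P(Y=g).$$
This quantity is unchanged by inversion and by multiplication by constants. If $Y,Y'$ are independent, then $\operatorname{at}(YY')\le\min(\operatorname{at}Y,\operatorname{at}Y')$.

Given a finite symmetric set $S\ni e$, let $X_t=s_1\cdots s_t$, where the $s_i$ are independent and uniform on $S$. Let $K$ be the normal subgroup of elements with finite conjugacy class. It contains every finite normal subgroup.

**Lemma 4.1.** *The group $K$ is finite. There is a finite $S_0\ni e$ such that, for every finite symmetric $S\supset S_0$, some $\rho\in(0,1)$ satisfies*
$$\operatorname{at}(X_t)\le\rho^t,\qquad \operatorname{at}(X_t^{-1}aX_t)\le\rho^t\qquad(t\ge0,\ a\notin K).$$

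*Proof.* As in [BIP, Proposition 4.11], no conjugation-invariant mean on $\Gamma$ vanishes on all finite sets. Such a mean would be left-invariant on $\mathbb S(\Gamma)$, since $x\mapsto\varphi(hx)-\varphi(hxh^{-1})$ lies in $c_0\Gamma$ for $\varphi\in\mathbb S(\Gamma)$.

If $K$ were infinite, a limit of uniform measures on growing finite unions of conjugacy classes would be such a mean. So $K$ is finite.

All conjugacy classes in $\Gamma\setminus K$ are infinite, so this set carries no conjugation-invariant mean. Hence the conjugation representation $\pi$ on $\ell^2(\Gamma\setminus K)$ has no almost invariant vectors. Choose a finite $S_0\ni e$ witnessing this.

For finite symmetric $S\supset S_0$, the spectrum of the self-adjoint contraction $|S|^{-1}\sum_{s\in S}\pi(s)$ omits $1$. It omits $-1$ because $e\in S$. Its norm is therefore at most some $\rho\in(0,1)$. The probabilities $\mathbb P(X_t^{-1}aX_t=g)$ are matrix entries of its $t$-th power, which gives the second bound. The first follows because $X_t$ determines $X_t^{-1}aX_t$. ∎

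## 5. Mixed identities

Fix a bounded non-trivial $f_0\in D_p(\Gamma)$. Enlarge $S_0$ so that it contains a set $Q$ for which (2.2) fails for $f_0$.

**Lemma 5.1.** *Let $S\supset S_0$ be finite and symmetric. There are a bounded $f\in D_p(\Gamma)$ and $\delta\in(0,1)$ such that, for all large $t$,*
$$\mathbb P\big(|f(X_t)-f(X_t')|\ge2\delta\big)\ge\delta,$$
*where $X_t'$ is an independent copy of $X_t$.*

*Proof.* We use a linear decomposition that resembles the Royden decomposition of [P]; compare [Go1]. Let $P=|S|^{-1}\sum_{s\in S}R_s$. By Kesten's formula and Lemma 4.1,
$$\|P\|_{\ell^2\to\ell^2}=\lim_t\mathbb P(X_{2t}=e)^{1/(2t)}<1.$$
By interpolation, $\|P\|_{\ell^p\to\ell^p}<1$. Therefore
$$f=f_0+\sum_{t\ge0}P^t(Pf_0-f_0)=\lim_tP^tf_0$$
is bounded and satisfies $Pf=f$ and $f-f_0\in\ell^p\Gamma$.

By the choice of $Q$, the function $f$ is non-constant on some coset $x\langle S\rangle$. After a left translation, it is non-constant on $\langle S\rangle$.

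The process $f(X_t)$ is a bounded martingale. Its variance is non-decreasing, and it is positive for large $t$ because the supports $S^t$ increase to $\langle S\rangle$. Thus $\mathbb E|f(X_t)-f(X_t')|^2$ is eventually bounded below by a positive constant. Since $f$ is bounded, the lemma follows. ∎

Call a sequence *negligible* if it is $O(n^{-D})$ for every $D$. Non-negative negligible sequences are closed under sums, positive powers, and multiplication by polynomials in $n$.

**Proposition 5.2.** *Let*
$$w=a_0x^{\epsilon_1}a_1\cdots x^{\epsilon_L}a_L,\qquad L\ge1,\quad\epsilon_i=\pm1,\quad a_i\in\Gamma,$$
*where $a_i\notin K$ whenever $1\le i<L$ and $\epsilon_{i+1}=-\epsilon_i$. Let $S\supset S_0$ be a finite symmetric set containing all the $a_i$. Then $\operatorname{at}(w(X_n))$ is negligible.*

The idea is that the endpoint of the random path confines a typical intermediate point to a set of polynomial size. By induction, intermediate points are too spread out to lie in such a set.

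*Proof.* Take $\rho,f,\delta$ from Lemmas 4.1 and 5.1. Let $n$ be large and put $m=\lfloor\sqrt n\rfloor$.

Substitute $s_1\cdots s_n$ for $x$ in $w$, without cancelling. This gives a word $y_1\cdots y_N$ in $S$, with $N=Ln+L+1$. It consists of $L$ *blocks* of $n$ random letters and $L+1$ *constant letters* $a_i$. Within each block the letters are independent and uniform.

For $0\le i,j\le N$ put
$$\gamma_{i,j}=(y_1\cdots y_i)^{-1}(y_1\cdots y_j),$$
so that $\gamma_{0,N}=w(X_n)$. For $T\ge n$ define
$$A(T)=\max\{\operatorname{at}(\gamma_{i,j}):m\le|i-j|\le T\}.$$

**Step 1: $A(n)\le\rho^{(m-1)/4}$.** A subword whose length lies between $m$ and $n$ contains at most one constant letter. If it contains none, its largest atom is at most $\rho^m$.

Otherwise it has the form $UaV$, where $U$ and $V$ consist of $u$ and $v$ random letters and $m-1\le u+v<n$. Suppose first that $a$ is the first or last letter of the whole word, or that the two adjacent blocks have the same sign. Then $U$ and $V$ involve disjoint sets of the variables $s_l$, so
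$$\operatorname{at}(UaV)\le\rho^{\max(u,v)}\le\rho^{(m-1)/2}.$$

If the adjacent blocks have opposite signs, then $a\notin K$, and $UaV$ has the law of $X_u^{-1}aX_v$. Inverting if necessary, assume $u\le v$. This element is the product of the independent elements $X_u^{-1}aX_u$ and $X_u^{-1}X_v$. Its largest atom is at most
$$\rho^{\max(u,v-u)}\le\rho^{v/2}\le\rho^{(m-1)/4}.$$

**Step 2: a recursion.** Put
$$\omega(y)=\max_{s\in S}|f(ys)-f(y)|,\qquad W=\|\omega\|_p<\infty,\qquad J=\lfloor n/(10m)\rfloor.$$
By Jensen's inequality, every $\Gamma$-valued random variable $Y$ satisfies
$$\mathbb E\,\omega(Y)\le W\operatorname{at}(Y)^{1/p}. \tag{5.1}$$
We claim that for $T\ge n$,
$$A(T+n/4)\le A(T)+(1-\delta)^J+J\frac{NW}\delta A(T)^{1/p}+J\Big(\frac{NW}\delta\Big)^pA(T). \tag{5.2}$$

It suffices to bound $\operatorname{at}(\gamma_{i,j})$ when $T<j-i\le T+n/4$. The part of the word between positions $i+n/4$ and $i+3n/4$ contains at most one constant letter. It therefore contains at least $n/5$ consecutive letters of a single block.

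Among these letters choose $J$ disjoint subwords $y_{k-m+1}\cdots y_{k+m}$, and let $\mathcal K$ be the set of their midpoints $k$. Every $k\in\mathcal K$ satisfies
$$m\le k-i\le T,\qquad m\le j-k\le T. \tag{5.3}$$

The $2J$ elements $\gamma_{k,k+m}$ and $\gamma_{k,k-m}$, for $k\in\mathcal K$, are independent copies of $X_m$. By Lemma 5.1, outside an event of probability at most $(1-\delta)^J$, some $k\in\mathcal K$ satisfies
$$|f(\gamma_{k,k+m})-f(\gamma_{k,k-m})|\ge2\delta. \tag{5.4}$$

Next we show that $f$ changes little along the rest of the path. For $k\in\mathcal K$ let
$$\Delta_k=|f(\gamma_{k,j})-f(\gamma_{k,k+m})|+|f(\gamma_{k,i})-f(\gamma_{k,k-m})|.$$
Telescoping gives
$$\Delta_k\le\sum_{l=k+m}^{j-1}\omega(\gamma_{k,l})+\sum_{l=i+1}^{k-m}\omega(\gamma_{k,l}).$$
There are at most $N$ terms, and each has $m\le|k-l|\le T$. By (5.1) and Markov's inequality,
$$\mathbb P(\Delta_k\ge\delta\text{ for some }k\in\mathcal K)\le J\frac{NW}\delta A(T)^{1/p}. \tag{5.5}$$
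This estimate uses no independence.

Fix a possible value $g$ of $\gamma_{i,j}$. It is a product of at most $N$ elements of $S$, so $\|b_f(g)\|_p\le NW$. Hence the deterministic set
$$I(g)=\{y\in\Gamma:|f(yg)-f(y)|\ge\delta\}$$
has at most $(NW/\delta)^p$ elements.

Suppose that $\gamma_{i,j}=g$, that $k$ satisfies (5.4), and that $\Delta_k<\delta$. Since $\gamma_{k,j}=\gamma_{k,i}\,g$, we obtain $\gamma_{k,i}\in I(g)$. By (5.3),
$$\mathbb P(\gamma_{k,i}\in I(g)\text{ for some }k\in\mathcal K)\le J(NW/\delta)^pA(T).$$
Adding this bound, the bound (5.5) and $(1-\delta)^J$ gives an upper bound for $\mathbb P(\gamma_{i,j}=g)$. This proves (5.2).

**Step 3: iteration.** Both $A(n)$ and $(1-\delta)^J$ are negligible, while $J,N=O(n)$. Apply (5.2) exactly $4L$ times, starting from $T=n$. The number of applications does not depend on $n$, so $A((L+1)n)$ is negligible. Finally, $m\le N\le(L+1)n$ for large $n$, so $\operatorname{at}(w(X_n))\le A((L+1)n)$. ∎

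*Proof of Theorem A(2).* A non-trivial element of $(\Gamma/K)*\langle x\rangle$ is either a non-trivial constant or the image of a word $w$ as in Proposition 5.2. The first case is immediate. In the second,
$$\mathbb P(w(X_n)\in K)\le|K|\operatorname{at}(w(X_n))\to0.$$
Hence $w(g)\notin K$ for some $g\in\Gamma$. ∎

## 6. C\*-simplicity

*Proof of Theorem A(3).* Suppose that $\Gamma/K$ is not C\*-simple. By (F3), there are an amenable subgroup $H\le\Gamma$ containing $K$ and a finite set $E\subset\Gamma\setminus K$ that meets every conjugate of $H$.

Fix a bounded non-trivial $f\in D_p(\Gamma)$ and put $b=b_f$. Fix $S,\rho$ as in Lemma 4.1, and let $B=\max_{s\in S\cup E}\|b(s)\|_p$. Let $\Lambda$ be any conjugate of $H$. All constants below are independent of $\Lambda$.

For each $y\in\Gamma$ choose $a(y)\in E\cap y\Lambda y^{-1}$. For $t\ge1$, the random element $Y_t=X_t^{-1}a(X_t)X_t$ lies in $\Lambda$ and satisfies
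$$\operatorname{at}(Y_t)\le|E|\rho^t,\qquad\|b(Y_t)\|_p\le(2t+1)B.$$
In particular, $\Lambda$ is infinite.

Let $\nu_t$ be the average of the laws of $Y_t$ and $Y_t^{-1}$. Let $\nu_0$ be a symmetric probability measure of full support on $\Lambda$ with $\sum_h\nu_0(h)\|b(h)\|_p^p\le1$. Such a measure exists because $b(e)=0$. Define the probability measure
$$\mu=\sum_{t\ge0}\lambda_t\nu_t,\qquad\lambda_t=\frac{(t+1)^{-p-2}}{\zeta(p+2)}.$$
Then
$$\sum_{h\in\Lambda}\mu(h)\|b(h)\|_p^p\le C_1. \tag{6.1}$$

For a finite non-empty $A\subset\Lambda$, let $t\ge1$ be least with $|E|\rho^t|A|\le1/2$. Then $t=O(1+\log|A|)$. A $\nu_t$-step from any point of $A$ leaves $A$ with probability at least $1/2$. Hence, for some $\kappa>0$,
$$\partial A\ge\tfrac12\lambda_t|A|\ge\kappa|A|^{1-1/(2p)}.$$

Apply Proposition 3.1, with $d=r=2p$, to $h\mapsto f(xh)$ for each coset $x\Lambda$. The energies $\mathcal E_{x\Lambda}$ of these functions sum to the left side of (6.1). Thus the boundary value
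$$f_\Lambda(x)=\lim_{h\in\Lambda,\ h\to\infty}f(xh)$$
exists for every $x\in\Gamma$, and
$$\|f-f_\Lambda\|_{2p}^{2p}\le C^{2p}\sum_{x\Lambda}\mathcal E_{x\Lambda}^2\le C^{2p}C_1^2.$$
So $\|f-f_\Lambda\|_{2p}\le C_2$ for every conjugate $\Lambda$ of $H$.

By (2.1), with $h\to\infty$ in $H$,
$$f_{gHg^{-1}}(x)=\lim_hf(xghg^{-1})=\lim_hf(xgh)=R_gf_H(x).$$
Consequently, for every $g\in\Gamma$,
$$\|b(g)\|_{2p}\le\|R_g(f-f_H)\|_{2p}+\|f_{gHg^{-1}}-f\|_{2p}\le2C_2.$$
This contradicts Lemma 2.1(ii). ∎

*Proof of Corollary B.* The statement is clear for finite groups. It therefore suffices to treat a group $\Gamma$ with an infinite normal subgroup $N$, possibly $\Gamma$ itself, that is amenable or satisfies a law.

Suppose that $\bar H^1(\Gamma,\ell^p\Gamma)\ne0$. The image $\bar N$ of $N$ in $\Gamma/K$ is a non-trivial normal subgroup. By Theorem A(3) and (F3), it is not amenable.

Suppose that $\bar N$ satisfies a law $v(x_1,\dots,x_k)$, and pick $a\in\bar N\setminus\{e\}$. In $(\Gamma/K)*\langle x\rangle$, the elements $x^iax^{-i}$, for $i\in\mathbb Z$, generate a free product of infinitely many copies of $\langle a\rangle$. This subgroup contains a free group with basis $u_1,\dots,u_k$.

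Each $u_i(g)$ lies in $\bar N$, for every $g\in\Gamma/K$. Hence $v(u_1,\dots,u_k)$ is a non-trivial element of $(\Gamma/K)*\langle x\rangle$ that vanishes under every substitution. This contradicts Theorem A(2).

Thus $\bar H^1(\Gamma,\ell^p\Gamma)=0$ for all $1<p<\infty$, and (F4) gives $\beta_1^{(2)}(\Gamma)=0$. ∎
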